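# Exact solution to macroscopic fluctuation theory for the symmetric exclusion process in finite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cumulant generating function of the height of the symmetric simple exclusion process on a ring, at any position and any time on the diffusive scale. This gives the large deviations of the current and of a tagged particle. The answer is expressed through two coupled scalar Riemann–Hilbert equations, which also give the current statistics of an open chain relaxing from a step. The formulas are proved for the lattice model, and they interpolate between the known infinite-volume and stationary results.

## 1. Introduction

Transport in a diffusive system of size $L$ has two regimes. For times $T\ll L^2$ the system behaves as if it were infinite, and the cumulants of the integrated current grow like $\sqrt T$. For $T\gg L^2$ it is stationary. Macroscopic fluctuation theory (MFT) [1] describes both regimes and the crossover between them by one pair of nonlinear equations. For interacting particles, however, exact solutions have been confined to the two extremes.

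For the symmetric simple exclusion process (SEP) on the infinite line, the statistics of the current and of a tagged particle were found by Bethe Ansatz [2, 3], and a closed equation for the associated profiles was discovered in [4]. Inverse scattering was applied to related models in [5, 6]. Mallick, Moriya and Sasamoto then mapped the MFT equations of SEP to the Ablowitz–Kaup–Newell–Segur (AKNS) system [7], and obtained the generating function of the height at a general position [8].

Later work has treated the half-line [9, 10], weak asymmetry [11], several species [12], a circle in the plane [13], the local time [14] and quenched half filling [15]. A lattice version of the closed equation is given in [16]. All these results concern infinite systems.

For finite systems the limit $T\to\infty$ is well understood [17, 18]. The crossover was recently studied by Suzuki and Sasamoto [19]. They obtained the current variance of the open SEP, and the full generating function for reflective Brownian motions. To our knowledge, the full generating function of SEP has not been found with both $L$ and $T$ finite.

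We obtain it here for a ring at any density and position (Theorem 1), and for two open geometries with arbitrary reservoir densities (Theorem 2). The difficulty is that the scattering amplitudes of [7, 8] evolve simply only because the fields vanish at infinity. We replace them by amplitudes that connect the initial time directly to the final time. These obey a quadratic Wronskian identity, a device familiar from the Y-systems of minimal surfaces [20].

Section 2 defines the models. Section 3 shows that a solution of the MFT equations gives the microscopic generating function. Section 4 constructs such solutions from the AKNS system, and section 5 derives the formula for the ring. Open chains are treated in section 6. Section 7 gives explicit expansions and compares them with earlier results, and section 8 contains concluding remarks.

## 2. Models and quantities

### 2.1 SEP on a ring

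Fix $L,T>0$, $X\in\mathbb R$ and $0<\bar\rho<1$. Particles on a ring of $\ell L$ sites jump at rate 1 to each empty neighbouring site. Initially the occupations $\eta_i$ are independent with mean $\bar\rho$.

We view the system as a periodic configuration on $\mathbb Z$. The height $N(x,t)$ counts the particles that start at sites $\le0$ and lie at sites $>x$ at time $t$, minus those that start at sites $>0$ and lie at sites $\le x$. Thus $N(0,t)$ is the integrated current $Q_t$. We want

$$\mu(\lambda)=\lim_{\ell\to\infty}\frac1\ell\log\big\langle e^{\lambda N(\ell X,\ell^2T)}\big\rangle. \tag{2.1}$$

Tag the rightmost particle that starts at a site $\le 0$. Its position $X_t$ satisfies $\mathbb P[X_t>x]=\mathbb P[N(x,t)>0]$, with the convention $X_t=-\infty$ on an empty ring.

### 2.2 SEP with open boundaries

In an open chain, the left and right end sites are replaced at rate 1 by independent Bernoulli variables with means $\rho_-$ and $\rho_+$. The initial occupations are independent, with mean $\rho_-$ at sites $\le0$ and $\rho_+$ at sites $>0$. The current $Q_t$ is measured across the bond $(0,1)$. We consider two geometries.

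- **(a)** The reservoirs are at $\pm\ell L/2$, so the step is at the centre.
- **(b)** The reservoirs are at $0$ and $\ell L$, so $Q_t$ is the current from the left reservoir.

As usual we set

$$\omega=(e^\lambda-1)\rho_-(1-\rho_+)+(e^{-\lambda}-1)\rho_+(1-\rho_-). \tag{2.2}$$

On the ring $\rho_\pm=\bar\rho$, so that $\omega=4\bar\rho(1-\bar\rho)\sinh^2(\lambda/2)$.

## 3. Macroscopic fluctuation theory

### 3.1 MFT equations

With $\chi=\rho(1-\rho)$, the MFT equations are

$$\rho_t=\rho_{xx}-2(\chi H_x)_x,\qquad H_t=-H_{xx}-(1-2\rho)H_x^2. \tag{3.1}$$

Put $F=\log\frac{\rho}{1-\rho}-H$. Given the second equation, the first is equivalent to

$$F_t=F_{xx}+(1-2\rho)F_x^2. \tag{3.2}$$

On the ring we impose

$$H(x+L,t)=H(x,t)+\lambda,\qquad F(x+L,t)=F(x,t)-\lambda, \tag{3.3}$$

$$F(x,0)=\nu-\lambda\Big\lceil \frac xL\Big\rceil,\qquad H(x,T)=\lambda\Big\lceil \frac{x-X}L\Big\rceil,\qquad \nu=\log\frac{\bar\rho}{1-\bar\rho}. \tag{3.4}$$

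We call a solution *regular* if $F$ and $H$ are smooth for $0<t<T$, are bounded on $[0,L]\times(0,T)$, and attain (3.4) almost everywhere.

### 3.2 MFT action

The link with the lattice model is the tilting argument of [21]. It uses two standard facts, stated here with time speeded up by $\ell^2$; see [21] and [22, section 3].

**(A) Superexponential estimate.** Consider $\int dt\sum_iG(i/\ell,t)\eta_i\eta_{i+1}$ with $G$ continuous. Replace $\eta_i\eta_{i+1}$ by the square of the mean occupation within distance $b\ell$ of $i$. For every $c>0$ and every initial law, the probability $P$ of an error larger than $c\ell$ satisfies $\lim_{b\to0}\limsup_{\ell}\ell^{-1}\log P=-\infty$.

**(B) Hydrodynamic limit.** Let $H_x$ be smooth and periodic, and multiply each jump rate by the exponential of the increment of $H$ along the jump. If the initial empirical density converges to a profile, then at later times it converges in probability to the corresponding solution of the first equation in (3.1).

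**Lemma 1.** *Suppose that a regular solution exists and that*

$$S_\varepsilon=-\int_0^L\log(1-\rho(x,\varepsilon))\,dx+\int_\varepsilon^{T-\varepsilon}\!\!\int_0^L\rho^2H_x^2\,dx\,dt$$

*tends to $S$ as $\varepsilon\to0$. Then the limit (2.1) exists and $\mu=S+L\log(1-\bar\rho)$.*

*Proof.* Let $y_m(t)$ be the unwound macroscopic trajectories of the particles on the ring. For functions $F_0,H_1$ obeying (3.3), set

$$Z(F_0,H_1;\tau)=\sum_{\eta(0)}\Big\langle\exp\sum_m\big[F_0(y_m(0))+H_1(y_m(\tau))\big]\Big\rangle_{\eta(0)}.$$

For the data (3.4) and $\tau=T$, this is $(1-\bar\rho)^{-\ell L}\langle e^{\lambda N}\rangle$.

First take the smooth data $F(\cdot,\varepsilon)$ and $H(\cdot,T-\varepsilon)$ on the time interval $[\varepsilon,T-\varepsilon]$. Relative to SEP, the process in (B) has density

$$\exp\Big\{\sum_m\big[H(y_m(t),t)\big]_\varepsilon^{T-\varepsilon}-\int dt\sum_i\Big[(H_t+H_{xx})\eta_i+\tfrac12H_x^2(\eta_i-\eta_{i+1})^2\Big]+O(1)\Big\}.$$

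By (3.1), the last bracket can be replaced by $H_x^2[\rho^2-(\eta_i-\rho)(\eta_{i+1}-\rho)]$ with a total error $O(1)$. Hence

$$Z=e^{\ell S_\varepsilon+O(1)}\langle e^{-R}\rangle_H,\qquad R=\int dt\sum_iH_x^2(\eta_i-\rho)(\eta_{i+1}-\rho).$$

Here $\langle\cdot\rangle_H$ refers to the process in (B), started from the product measure with profile $\rho(\cdot,\varepsilon)$.

The density above has second moment $e^{O(\ell)}$, so (A) also holds for this process. It replaces $R$ by a sum of squares. Since $|R|\le C\ell$, we get $\langle e^{-R}\rangle_H\le e^{o(\ell)}$. Together, (A) and (B) give $\langle R\rangle_H=o(\ell)$, so Jensen's inequality yields the opposite bound. Thus $\ell^{-1}\log Z\to S_\varepsilon$.

It remains to remove $\varepsilon$. Since $\eta_i\le1$, changing the data changes $\ell^{-1}\log Z$ asymptotically by at most their $L^1$ distance over a period. This distance tends to zero with $\varepsilon$.

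Extending the duration by $2\varepsilon$ inserts a factor $e^{\lambda q}$, where $q$ is the current through one bond. Smooth the staircase $H(\cdot,T)$ on the scale $\sqrt\varepsilon$. Both the resulting error and the time integral in the density above are then $O(\ell\sqrt\varepsilon)$. So $\langle e^{\pm\lambda q}\rangle\le e^{C\ell\sqrt\varepsilon}$ from every configuration, and Jensen's inequality gives the lower bound $e^{-C\ell\sqrt\varepsilon}$. Now let $\varepsilon\to0$. ∎

It therefore suffices to construct one regular solution.

## 4. Solution to the MFT equations on a ring

We run the mapping of [7] backwards, starting from the integrable system.

### 4.1 The AKNS system

For $g\ge0$ and $\theta\in\mathbb R$, consider

$$u_t=u_{xx}-2nu,\qquad v_t=-v_{xx}+2nv,\qquad n=uv, \tag{4.1}$$

$$u(x,0)=g\sum_{j\in\mathbb Z}e^{-j\theta}\delta(x-jL),\qquad v(x,T)=\sum_{j\in\mathbb Z}e^{j\theta}\delta(x-X-jL). \tag{4.2}$$

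Let $\mathcal B$ be the Banach space of continuous functions on $\mathbb R\times(0,T)$ that are $L$-periodic in $x$ and have finite norm $\|n\|=\sup\,(t(T-t))^{3/4}|n|$.

System (4.1) is also a mean field game with repulsive interaction [23]. The uniqueness argument below is the monotonicity argument of Lasry and Lions [24].

**Lemma 2.** *There is exactly one real solution of (4.1), (4.2) with $n\in\mathcal B$. It is analytic in $(g,\theta)\in[0,\infty)\times\mathbb R$.*

*Proof.* Given $n\in\mathcal B$, solve the two linear equations by the Feynman–Kac formula, and write the product of the solutions as $g\Phi(n)$. We must solve $n=g\Phi(n)$.

The map $\Phi$ is analytic in $(n,\theta)$. Each factor is bounded by $e^{C\|n\|}$ times its value at $n=0$, so

$$|\Phi(n)|\le Ce^{C\|n\|}(t(T-t))^{-1/2}.$$

Interior parabolic estimates and the Arzelà–Ascoli theorem then show that $\Phi$ is compact on $\mathcal B$. Schauder's theorem gives a fixed point in the set $0\le n\le g\Phi(0)$.

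Let $W$ be the finite measure obtained by summing, with weights $e^{j\theta}$, the unnormalized Brownian bridge measures from $(0,0)$ to $(X+jL,T)$. For a path $\gamma$ write $\varphi[\gamma]=\int_0^T\varphi(\gamma_t,t)\,dt$. Unfolding the period gives

$$(\varphi,\Phi(n)):=\int_0^T\!\!\int_0^L\varphi\,\Phi(n)\,dx\,dt=\int W(d\gamma)\,\varphi[\gamma]\,e^{-2n[\gamma]}. \tag{4.3}$$

Two real fixed points therefore satisfy

$$(n-n',n-n')=g\,(n-n',\Phi(n)-\Phi(n'))\le0,$$

so they coincide. Similarly $(\varphi,\Phi'(n)\varphi)\le0$, so $1-g\Phi'(n)$ is injective. It is invertible by the Fredholm alternative, and the analytic implicit function theorem applies. ∎

For $g>0$ and $0<t<T$, both $u$ and $v$ are positive. A shift by $L$ multiplies $u$ by $e^{-\theta}$ and $v$ by $e^\theta$. By local parabolic regularity they are smooth up to $t=0$ and $t=T$, away from the delta functions. Duhamel's formula shows that $v$ is continuous at $t=0$ and $u$ at $t=T$. The mass is conserved:

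$$M=\int_0^Ln\,dx=g\,v(0,0)=g\int W(d\gamma)\,e^{-2n[\gamma]}. \tag{4.4}$$

The upper bounds on $u$, $v$ and their derivatives are locally uniform in $(g,\theta)$, also for nearby complex values.

### 4.2 Linear problems

Equations (4.1) are the compatibility condition of

$$\psi_x=\begin{pmatrix}0&v\\u&ik\end{pmatrix}\psi,\qquad \psi_t=\begin{pmatrix}n&ikv-v_x\\iku+u_x&-k^2-n\end{pmatrix}\psi. \tag{4.5}$$

This is the pair of [8], with $2k$ renamed $k$ and a scalar factor removed. The Wronskian of two solutions is proportional to $e^{ikx-k^2t}$.

At $t=0$, the component $\psi_1$ is continuous and $\psi_2$ jumps by $ge^{-j\theta}\psi_1$ at $jL$. At $t=T$, the component $\psi_2$ is continuous and $\psi_1$ jumps by $e^{j\theta}\psi_2$ at $X+jL$. These rules hold because the other field stays bounded near each delta function.

The translation

$$(\mathcal T\psi)(x,t)=\big(\psi_1(x+L,t),\ e^\theta\psi_2(x+L,t)\big)$$

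acts on the two-dimensional space of solutions. Its determinant is $w=e^{\theta+ikL}$.

### 4.3 Mapping back to MFT

Take $g>0$ and $k=0$. At every nonsingular base point $(x,t)$, the matrix of $\mathcal T$ has positive entries. By the Perron–Frobenius theorem its eigenvalues are $e^{(\theta\pm\lambda)/2}$ for some $\lambda>0$. The corresponding solutions are $(p_1,p_2)$ and $(q_1,-q_2)$, with all four functions positive.

Normalize the Wronskian by $p_1q_2+p_2q_1=1$, and define

$$\rho=p_1q_2\in(0,1),\qquad H=\log\frac{p_1}{q_1},\qquad F=\log\frac{q_2}{p_2}. \tag{4.6}$$

The first equation of (4.5) gives

$$H_x=\frac{v}{p_1q_1}>0,\qquad F_x=-\frac{u}{p_2q_2}<0,\qquad n=-\chi F_xH_x, \tag{4.7}$$

$$\partial_x\log(p_1,q_1,p_2,q_2)=\big((1-\rho)H_x,\ -\rho H_x,\ -\rho F_x,\ (1-\rho)F_x\big). \tag{4.8}$$

By (4.5), $p_1$ and $q_1$ solve $\varphi_t+\varphi_{xx}=2n\varphi$, while $p_2$ and $q_2$ solve $\varphi_t=\varphi_{xx}-2n\varphi$. Taking differences of logarithms and using (4.8), we obtain (3.1) and (3.2). The eigenvalues give (3.3), and also

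$$\theta=\int_0^L(1-2\rho)H_x\,dx. \tag{4.9}$$

Between the delta functions, $p_2,q_2$ are constant at $t=0$ and $p_1,q_1$ are constant at $t=T$. After a rescaling $(p,q)\to(cp,q/c)$, conditions (3.4) therefore hold for some $\nu$.

The four functions are monotone and quasi-periodic in $x$. They are also continuous and positive on a closed vertical segment that avoids the singular points. Their logarithms are thus bounded on $[0,L]\times(0,T)$, and the solution is regular.

## 5. Cumulant generating function for finite $L$

### 5.1 Amplitudes between initial and final times

Let $s$ be the solution of (4.5) that equals $(1,0)$ for $t=0$ and $-L<x<0$. Define the entire functions

$$a_j(k)=s_1(x,T),\qquad X+(j-1)L<x<X+jL.$$

Applying $\mathcal T$ to $s$ raises $j$ by one. At the base point $(0^-,0)$, the matrix of $\mathcal T$ is

$$\begin{pmatrix}1&\hat v\\0&w\end{pmatrix}\begin{pmatrix}1&0\\g&1\end{pmatrix},\qquad \hat v(k)=\int_0^Lv(x,0)e^{ikx}dx.$$

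The Cayley–Hamilton theorem gives

$$a_{j+1}-(1+w+g\hat v)\,a_j+w\,a_{j-1}=0. \tag{5.1}$$

Evaluation at $t=0$ shows that $\det(s,\mathcal Ts)=gw\,e^{ikx-k^2t}$. At the point $(X+jL,T)$, the jump rule gives $s_2=e^{-j\theta}(a_{j+1}-a_j)$, and likewise for $\mathcal Ts$. Evaluating the same Wronskian there and shifting $j$, we find

$$a_{j-1}a_{j+1}-a_j^2=g\,w^jE(k),\qquad E(k)=e^{ikX-k^2T}. \tag{5.2}$$

The right side contains no unknown function. This identity replaces the time evolution of the scattering amplitudes.

We also need two estimates:

$$|a_j(k)|\le e^{C(1+|k|^2)},\qquad a_j(k)\to1\ \text{ as }\operatorname{Re}k\to\pm\infty\text{ with }\operatorname{Im}k\text{ bounded}. \tag{5.3}$$

To prove them, transport $s$ up a vertical line in $-L<x<0$ that avoids the singular points, and then along $t=T$. Gronwall's inequality gives the first estimate.

For the second, write $s_2=(iu/k)s_1+z$ on the vertical line. The terms of order one in $\partial_ts_1$ cancel, and

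$$\partial_ts_1=-\frac{iuv_x}{k}s_1+(ikv-v_x)z,\qquad \partial_tz=-k^2z+O(|s_1|+|z|),\qquad z|_{t=0}=0.$$

Hence $\sup|z|\le C|k|^{-2}\sup|s_1|$, and so $s=(1,0)+O(1/k)$. Along $t=T$, the Riemann–Lebesgue lemma shows that $s_2$ remains $o(1)$. The jumps of $s_1$ are then $o(1)$ as well, which proves (5.3).

### 5.2 Determination of $g$ and $\theta$

Let $p_2^0,q_2^0$ be the values of $p_2,q_2$ on $(-L,0)$ at $t=0$. Let $q_1^0$ be the value of $q_1$ on $(X-L,X)$ at $t=T$. At $k=0$ we have $s=q_2^0\,(p_1,p_2)+p_2^0\,(q_1,-q_2)$, and so

$$a_j(0)=p_2^0q_1^0\,e^{j(\theta-\lambda)/2}\,(1+e^{\nu+j\lambda}). \tag{5.4}$$

Together with (5.2), this gives

$$g=\omega\,a_0(0)^2,\qquad \frac{a_1(0)}{a_0(0)}=e^{\theta/2}\big[\bar\rho e^{\lambda/2}+(1-\bar\rho)e^{-\lambda/2}\big]. \tag{5.5}$$

These two relations determine $\lambda>0$ and $\bar\rho$ from $(g,\theta)$. Indeed, the numbers $c_\pm=\bar\rho e^{\pm\lambda/2}+(1-\bar\rho)e^{\mp\lambda/2}$ have product $1+\omega$ and sum $2\cosh(\lambda/2)$. We must still show that every pair $(\lambda,\bar\rho)$ occurs.

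**Lemma 3.** *The map $(g,\theta)\mapsto(\lambda,\nu)$ is an analytic diffeomorphism of $(0,\infty)\times\mathbb R$ onto itself.*

*Proof.* The half-plane is simply connected, so it suffices to show that the map has an injective differential and is proper.

Take a variation of $(g,\theta)$ with $\delta\lambda=\delta\nu=0$. By Cauchy's estimates, $\delta F$ and $\delta H$ are bounded, and continuous away from the singular points. They are periodic, and $\delta F(\cdot,0)=\delta H(\cdot,T)=0$. Linearizing (3.1) gives

$$\frac{d}{dt}\int_0^L\delta\rho\,\delta H\,dx=2\int_0^L\big[\chi(\delta H_x)^2+H_x^2(\delta\rho)^2\big]dx.$$

The integral on the left equals $\int\chi(\delta H)^2\ge0$ at $t=0$ and vanishes at $t=T$. Hence $\delta\rho=\delta H_x=0$. Then $\delta n=0$ by (4.7) and $\delta\theta=0$ by (4.9). Finally $\delta g=0$, because $n=g\Phi(n)$.

Now let $(\lambda,\nu)$ stay in a compact set. By (4.9), $|\theta|\le\lambda$. Since $a_0=1$ at $g=0$, the first relation in (5.5) keeps $g$ away from zero.

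For an upper bound, let $r$ be the conserved mean of $\rho$ and put $J=\chi(H_x-F_x)$. Equations (3.1) give

$$\frac d{dt}\int_0^L(\rho-r)\Big(H-\frac{\lambda x}L\Big)dx=\int_0^L\big[\rho(1-r)+r(1-\rho)\big]H_x^2\,dx-\frac\lambda L\int_0^LJ\,dx.$$

Because $H$ and $F$ are monotone, the integral on the left is at most $L\lambda$ in modulus, and $\int J\,dx\le\lambda/2$. The square bracket is at least $\chi$. Hence

$$\iint\chi H_x^2\le2L\lambda+\frac{T\lambda^2}{2L}.$$

Time reversal exchanges $F$ and $H$, so the same bound holds for $\iint\chi F_x^2$. By (4.7), $M$ is bounded. Jensen's inequality in (4.4), with $(n,\Phi(0))\le CM$, gives $M\ge cg\,e^{-CM}$. So $g$ is bounded. ∎

### 5.3 Riemann–Hilbert problem

The characteristic equation of (5.1) is

$$(\zeta-1)(\zeta-w)=g\hat v\,\zeta.$$

Choose $\kappa$ large. On a neighbourhood of the region $|\operatorname{Im}k|\ge\kappa$, the modulus of $w$ is either small or large, and $g\hat v/(1-w)=O(1/\kappa)$. So there is a unique root $\zeta(k)$ close to 1. It is analytic and tends to 1 along horizontal lines. The other root is $w/\zeta$. By (4.4),

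$$\zeta=1+\frac{iM}k+o(1/k),\qquad k\to i\infty. \tag{5.6}$$

In this region write $a_j=A_j+B_j$, with $A_j=A_0\zeta^j$ and $B_j=B_0(w/\zeta)^j$. For $g>0$, identity (5.2) shows that $A_j$ never vanishes and that

$$B_j=\frac{g\,w^je^{ikX-k^2T}}{A_j\,D},\qquad D=\frac{A_1^2}{wA_0^2}-2+\frac{wA_0^2}{A_1^2},\qquad w=e^{\theta+ikL}. \tag{5.7}$$

We claim that $A_0=(\zeta a_1-wa_0)/(\zeta^2-w)$ is bounded in both half-planes. By (5.3), it is $O(e^{C|k|^2})$ and tends to 1 along every horizontal line. Its inverse, $(a_0-A_0)D/(gE)$, obeys the same growth bound.

Subtract from $\log|A_0|$ the Poisson integral of its boundary values. The difference is harmonic, is $O(|k|^2)$, and vanishes on the boundary. By reflection it equals $(c_1+c_2\operatorname{Re}k)(|\operatorname{Im}k|-\kappa)$. It tends to zero along horizontal lines, so $c_1=c_2=0$. This proves the claim.

Let $\Gamma$ be the boundary of the strip $|\operatorname{Im}k|<\kappa$, with the lower line oriented to the right and the upper line to the left. On $\Gamma$, the function $B_j$ has Gaussian decay. Subtract its Cauchy integral from $a_j$ inside the strip and from $A_j$ outside. The result has no jump, is bounded, and tends to 1 along the real axis. By Liouville's theorem, for $j=0,1$,

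$$\boxed{\;1+\int_\Gamma\frac{dk'}{2\pi i}\,\frac{B_j(k')}{k'-k}=\begin{cases}A_j(k),&|\operatorname{Im}k|>\kappa,\\ a_j(k),&|\operatorname{Im}k|<\kappa.\end{cases}\;} \tag{5.8}$$

Comparison with (5.6) gives

$$M=\int_\Gamma\frac{dk}{2\pi}\,\big[B_1(k)-B_0(k)\big]. \tag{5.9}$$

With (5.7), the first line of (5.8) is a closed system for two functions $A_0,A_1$ of one variable. We made no assumption on the zeros of $a_j$, so solitons need no separate treatment.

It remains to specify the solution. One value of $\kappa$ works for all $(g,\theta)$ in any given compact set. By Lemma 2, the $A_j$ are analytic in $g\ge0$ as bounded functions on $\Gamma$, and they equal 1 at $g=0$. Since $B_j$ carries a factor $g$, iteration of (5.8) fixes all their Taylor coefficients at $g=0$. Hence (5.8) has exactly one such analytic family of solutions.

### 5.4 Cumulant generating function

By (4.8) and the linear equation for $q_1$,

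$$\rho^2H_x^2=(\partial_x\log q_1)^2=2n-(\partial_t+\partial_x^2)\log q_1.$$

Since $\partial_x\log q_1$ is periodic and $1-\rho=p_2q_1$, the action of Lemma 1 is

$$S_\varepsilon=2(T-2\varepsilon)M-\int_{-L}^0\log\big[p_2(x,\varepsilon)\,q_1(x,T-\varepsilon)\big]dx.$$

Use dominated convergence, the identity $\int_{-L}^0\lceil(x-X)/L\rceil\,dx=-X$, and $p_2^0q_1^0=(1-\bar\rho)a_0(0)$ from (5.4). This gives

$$S=2TM-L\log\big[(1-\bar\rho)a_0(0)\big]+\tfrac12X(\theta-\lambda).$$

Lemmas 1 and 3 now give formula (5.10) below for all $\lambda>0$.

Particle–hole symmetry gives $\mu(\lambda,\bar\rho)=\mu(-\lambda,1-\bar\rho)-\lambda X$. The same substitution leaves (5.5) unchanged, so the formula extends to $\lambda<0$. At $\lambda=0$ we have $g=\theta=0$. The Jacobian of (5.5) in $(g,\theta)$ is triangular and invertible there, so analyticity holds at this point too. We have proved the following.

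**Theorem 1.** *For all $L,T>0$, $X\in\mathbb R$, $0<\bar\rho<1$ and $\lambda\in\mathbb R$, the limit (2.1) exists, is real analytic in $\lambda$, and equals*

$$\boxed{\;\mu(\lambda)=2TM-L\log a_0(0)+\frac X2(\theta-\lambda).\;} \tag{5.10}$$

*Here $a_0$, $a_1$ and $M$ are given by the solution of (5.7)–(5.9) that is analytic in $g\ge0$ and has $A_0=A_1=1$ at $g=0$. The pair $(g,\theta)$ is the unique solution of (5.5) in $[0,\infty)\times\mathbb R$.*

In particular, there is no dynamical phase transition at any finite time.

The tagged particle follows. We have $\mu'(0)=-\bar\rho X$. Comparing with the smooth solution $H=-F=\lambda x/L$, as in the proof of Lemma 1, gives $\mu=T\lambda^2/4L+O(1+|\lambda|)$. By the Gärtner–Ellis theorem, the height satisfies a large deviation principle with a finite continuous rate function. Therefore, for $X>0$,

$$\lim_{\ell\to\infty}\frac1\ell\log\mathbb P\big[X_{\ell^2T}>\ell X\big]=\min_\lambda\mu(\lambda). \tag{5.11}$$

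## 6. Open boundaries

We first treat half filling by a reflection, an idea used for the half-line in [10]. We then use the fact that the answer depends only on $\omega$.

### 6.1 Half filling

Take $X=\theta=0$ on the ring. By uniqueness, $u$ and $v$ are even, so $(q_1,q_2)(x)$ is proportional to $(p_1,p_2)(-x)$. It follows that $H(x)+H(-x)$ and $F(x)+F(-x)$ are opposite constants. By (3.4) they equal $\lambda$ and $2\nu-\lambda$, so $\nu=0$.

By Lemma 3, the half-line $\theta=0$ then maps onto the half-line $\nu=0$. The ring generating function at $\bar\rho=1/2$ and $X=0$ is thus a function $\Psi(\omega;L,T)$ of $\omega\ge0$, with the parametric form

$$\omega=\frac g{a_0(0)^2},\qquad \Psi=2TM-L\log a_0(0)\qquad(X=\theta=0). \tag{6.1}$$

At $x=0$ and $x=\pm L/2$, this solution has $\rho=1/2$, and $H=-F$ is constant in time. These are the boundary conditions for reservoirs of density $1/2$.

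Facts (A) and (B) also hold with reservoirs, when $H$ is constant in time at the ends [25]. The proof of Lemma 1 then applies, provided a particle created or removed at an end starts or finishes its trajectory there. The summation by parts adds one term to $S_\varepsilon$, namely

$$\tfrac12\int\big[H_x(\text{left end})-H_x(\text{right end})\big]dt.$$

In geometry (a) this term vanishes by periodicity. The generating function is therefore $\Psi(\omega;L,T)$.

In geometry (b), restrict the ring solution with parameters $(2L,2\lambda)$ to $[0,L]$. Since $\rho(-x)=1-\rho(x)$, the open action minus half the ring action is

$$\frac12\int_0^L(F+H)(x,\varepsilon)\,dx-\frac12\iint\big[(1-2\rho)H_x^2+H_{xx}\big]=\frac12\int_0^L\big[F(x,\varepsilon)+H(x,T-\varepsilon)\big]dx.$$

This tends to zero with $\varepsilon$. As $\sinh^2\lambda=4\omega(1+\omega)$, the generating function is $\frac12\Psi(4\omega(1+\omega);2L,T)$.

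### 6.2 General densities

The dependence on $\omega$ alone goes back to [17, 2]. We use the stirring argument, as in [16], with each reservoir supplying fresh labels.

If $K$ labels have passed from the left of the bond $(0,1)$ to its right, then $K$ have passed the other way. Their occupations are independent of each other and of the stirring. Hence

$$\langle e^{\lambda Q}\rangle=\langle(1+\omega)^K\rangle,$$

and the law of $K$ does not involve $\rho_\pm$. This extends section 6.1 to all parameters with $\omega\ge0$.

For $\omega<0$ we use the following theorem [26]. In symmetric exclusion on a finite graph with a deterministic initial state, the number of particles in any set is distributed as a sum of independent Bernoulli variables.

The variable $K$ is the current for $\rho_-=1$ and $\rho_+=0$. A reservoir is the limit, as $m\to\infty$, of $m$ extra sites joined to the end site at rate $1/m$. In this limit $K$ is dominated by a fixed Poisson variable. Thus $\log\langle(1+\omega)^K\rangle$ is a limit of sums $\sum_i\log(1+\omega\pi_i)$ with $\pi_i\in[0,1]$.

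It is therefore analytic on $\mathbb C\setminus(-\infty,-1]$, and bounded on compact subsets by $C\langle K\rangle$. Convergence at one $\omega>0$ and Jensen's inequality give $\langle K\rangle=O(\ell)$. Vitali's theorem completes the proof of the next result.

**Theorem 2.** *For all $\rho_\pm\in[0,1]$, $L,T>0$ and $\lambda\in\mathbb R$,*

$$\lim_{\ell\to\infty}\frac1\ell\log\big\langle e^{\lambda Q_{\ell^2T}}\big\rangle=\begin{cases}\Psi(\omega;L,T)&\text{in geometry (a)},\\[2pt] \frac12\Psi\big(4\omega(1+\omega);2L,T\big)&\text{in geometry (b)}.\end{cases} \tag{6.2}$$

*Each right side is given by (6.1) for $\omega\ge0$. It extends analytically in $\omega$ to $\mathbb C\setminus(-\infty,-1]$, and this extension is meant when $-1<\omega<0$.*

Consequently the Taylor series of (6.2), re-expanded in $(\sqrt{1+\omega}-1)/(\sqrt{1+\omega}+1)$, converges for all physical parameters.

## 7. Cumulants and limiting cases

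The limits in this section are taken order by order in $\lambda$ or $\omega$, that is, cumulant by cumulant.

### 7.1 Expansion in residues

At each order in $g$, the functions $B_j$ are meromorphic, with poles only at $k_m=(2\pi m+i\theta)/L$. Every cumulant is therefore an explicit multiple sum of residues. The first iteration gives

$$A_0\simeq1+\frac g{L^2}\sum_m\Big[\frac{E(k_m)}{(k-k_m)^2}+\frac{E'(k_m)}{k-k_m}\Big],\qquad A_1-A_0\simeq\frac{ig}L\sum_m\frac{E(k_m)}{k-k_m}.$$

Inserting this in (5.5) and (5.10), and now taking $k_m=2\pi m/L$, we find

$$\mu=-\lambda\bar\rho X+\lambda^2\,\frac{\bar\rho(1-\bar\rho)}L\Big[T+\frac{X^2}2+\sum_{m\ne0}\frac{1-e^{-k_m^2T}\cos k_mX}{k_m^2}\Big]+O(\lambda^3).$$

This agrees with the variance given by linear fluctuating hydrodynamics.

### 7.2 Infinite volume

Let $L\to\infty$ with $\kappa$ fixed. Then $w$ is exponentially small on the upper line of $\Gamma$ and exponentially large on the lower line. So $B_0$ vanishes exponentially, $L\log a_0(0)\to0$ and $g\to\omega$.

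The function $B_1$ survives only on the lower line, where

$$a_1/A_1=1+\omega e^{ikX-k^2T}.$$

This is the scalar Riemann–Hilbert problem of [8]. With $\xi=X/\sqrt{4T}$, it gives

$$M=\int\frac{dk}{2\pi}\log(1+\omega E),\qquad \log a_1(0)=-\frac12\sum_{m\ge1}\frac{(-\omega)^m}m\operatorname{erfc}(-\sqrt m\,\xi).$$

Formula (5.10) becomes

$$\frac\mu{\sqrt T}=-\sum_{m\ge1}\frac{(-\omega)^m}{m^{3/2}}\Big[\frac{e^{-m\xi^2}}{\sqrt\pi}+\sqrt m\,\xi\operatorname{erf}(\sqrt m\,\xi)\Big]-\xi\log\frac{1+(e^\lambda-1)\bar\rho}{1+(e^{-\lambda}-1)\bar\rho},$$

which is the result of [3, 8] at $\rho_\pm=\bar\rho$. In the same limit, (6.2) reduces to the step formula of [2] and the half-line formula of [9, 10].

### 7.3 Long times

Set $X=\theta=0$. A residue at $k_m\ne0$ carries a factor $e^{-k_m^2T}$. Up to errors $O(T^Ce^{-4\pi^2T/L^2})$ at each order, we may therefore replace $\Gamma$ by a small circle around the origin.

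The resulting equations can be solved in closed form. Let $Y=\sqrt{k^2-\beta^2}$, cut along $[-\beta,\beta]$ and with $Y\sim k$ at infinity. Take

$$\zeta=e^{iL(k-Y)/2},\qquad A_0=\frac{k+Y}{2Y}\exp\Big[\frac Y{2\pi}\int_{-\beta}^\beta\frac{h(k')\,dk'}{(k-k')\sqrt{\beta^2-k'^2}}\Big],$$

$$h(k)=\log\frac{g\,e^{-k^2T}(\beta^2-k^2)}{\beta^2\sinh^2\big(\frac L2\sqrt{\beta^2-k^2}\big)}.$$

The two boundary values of $A_0$ on the cut have product $gE/D$, and those of $\zeta$ have product $w$. Crossing the cut thus exchanges $A_j$ and $B_j$. Their sum has no jump, and its singularities at $\pm\beta$ are removable. So (5.8) holds provided $A_0\to1$ at infinity. This condition reads $\int_0^\pi h(\beta\cos\phi)\,d\phi=0$, and it fixes $\beta^2$ as a power series in $g$.

We find $M=L\beta^2/4$ and $a_0(0)=e^{h(0)/2}$, so that $\omega=\sinh^2(L\beta/2)$. With $\alpha=\operatorname{arcsinh}\sqrt\omega$, equation (6.1) gives

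$$\Psi\simeq\frac TL\,\alpha^2+\frac L\pi\int_0^\pi\log\frac{\sin\phi\,\sinh\alpha}{\sinh(\alpha\sin\phi)}\,d\phi. \tag{7.1}$$

The first term is the stationary result of [17]. The second gives the constant term of every cumulant, and the remaining corrections decay exponentially in $T$.

## 8. Concluding remarks

The factorization that solves the MFT of SEP on the line is the infinite-volume limit of the two equations (5.8). They describe the whole crossover to long times for the current and a tagged particle on a ring, and for the current in two open geometries.

At finite $L$ and $T$ the equations are nonlinear, and we have not reduced them to a quadrature. They give each cumulant by residues, and the full generating function by analytic continuation.

An open chain with a third initial density, as considered in [19], or with an off-centre step, has several delta functions per period. We expect the same Wronskian argument to give a larger system of equations in those cases, but we have not proved this.
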